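\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Rips}{Rips}
\DeclareMathOperator{\dep}{dp}
\newcommand{\g}{\mathbf{g}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}

\title{\bf The Whitehead problem for Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The isomorphism problem for Coxeter groups has recently been solved by Fioravanti. We treat the finer question of where an isomorphism can send given elements. For every Coxeter group $W$ of finite rank, there is an algorithm which decides whether two finite lists of elements and conjugacy classes differ by an automorphism of $W$, and the stabilizer of such a list is of type $F_\infty$. Both facts come from a coarse form of peak reduction which holds in all Coxeter groups.
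\end{abstract}

\maketitle

\section{Introduction}

Let $(W,S)$ be a Coxeter system of finite rank, with length function $\ell$ and set of reflections $T:=S^W$. A \emph{peripheral structure} on $W$ is a list $\g=(g_0;[g_1],\dots,[g_k])$, where $g_0$ is a finite, possibly empty, tuple of elements of $W$ and each $[g_i]$ is a finite tuple taken up to simultaneous conjugation. Its \emph{length} $\|\g\|=\|\g\|_S$ is the minimum, over all representatives, of the sum of the lengths of the entries. The group $\Aut(W)$ acts on peripheral structures. The \emph{Whitehead problem} asks for an algorithm deciding whether two of them lie in the same orbit.

The study of isomorphisms between Coxeter groups has followed a programme described by Mühlherr in \cite{Mu}. A theorem of Howlett and Mühlherr and the angle-deformations of Marquis and Mühlherr \cite{MM} reduce the isomorphism problem to Coxeter generating sets $R\subseteq T$ which are \emph{sharp-angled}, meaning that each pair in $R$ generating a finite group is conjugate to a pair in $S$. Fioravanti \cite{Fi} proved that these sets are related by conjugation and by the twists of \cite{BMMN}. He deduced that the isomorphism problem is decidable and that $\Aut(W)$ is finitely generated.

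These results allow one to enumerate the isomorphisms between two Coxeter groups. They do not tell whether one of them sends a given element to another, because they give no bound on the length of that element along a sequence of twists. Our first result settles this question.

\begin{thm}\label{thm1}
The Whitehead problem is solvable in every Coxeter group $W$ of finite rank. More precisely, there is an algorithm which decides in exponential time whether two peripheral structures on $W$ differ by an automorphism, and which finds one if they do.
\end{thm}

\noindent
The automorphisms in question form a coset of a stabilizer, about which we prove the following.

\begin{thm}\label{thm2}
The stabilizer in $\Aut(W)$ of a peripheral structure is of type $F_\infty$; in particular, it is finitely presented. If $g_0$ is empty, the same is true of its image in $\Out(W)$.
\end{thm}

\noindent
For free groups, the orbit problem was solved by Whitehead \cite{Wh}, and McCool \cite{Mc} showed that stabilizers are finitely presented. Both results rest on peak reduction. Here is our substitute for it.

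\begin{thm}\label{thm3}
There are a finite set $\Sigma\subseteq\Aut(W)$ and a constant $\kappa$ with the following property. For each peripheral structure $\g$, every $\varphi\in\Aut(W)$ can be written as $\varphi=\theta_m\cdots\theta_1$ with $\theta_i\in\Sigma$ and
$$\|\theta_i\cdots\theta_1\g\|\le\kappa\max\{\|\g\|,\|\varphi\g\|\}\qquad(1\le i\le m).$$
\end{thm}

\noindent
For Coxeter generating sets, we obtain the following consequences.

\begin{cor}\label{cor}
\begin{itemize}
\item[a)] It is decidable whether a finite subset of $W$ is contained in some Coxeter generating set of $W$.
\item[b)] There is a constant $\kappa'$ such that, for each $\g$, any two sharp-angled Coxeter generating sets $R,R'$ are joined by a sequence $R=R_0,\dots,R_m=R'$ with $\|\g\|_{R_i}\le\kappa'\max\{\|\g\|_R,\|\g\|_{R'}\}$, in which each step is an elementary twist or the conjugation by an element of the current set.
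\end{itemize}
\end{cor}

The proofs of the three theorems use neither twists nor the solution of the isomorphism problem. We first embed $W$ as a retract in a group $G$ which acts cocompactly on a CAT(0) cube complex. We then consider certain partitions of $G$, called \emph{cuts}, and assign weights to them. The cuts of least weight turn out to be nested unless their types are orthogonal. As a result, every choice of weights yields a cubulation of $G$ of bounded covolume, hence a presentation of $W$ of bounded size, hence an automorphism of $W$ up to bounded error. To pass from one automorphism to another we interpolate linearly between weights, while making it expensive to cut through $\g$.

\subsection*{Remarks}

\noindent
{\bf 1.} Dahmani and Guirardel \cite{DG} solved the Whitehead problem for word-hyperbolic groups, which covers the word-hyperbolic Coxeter groups. Kharlampovich and Ventura \cite{KV} treated toral relatively hyperbolic groups, and Day \cite{Da} extended the theorems of Whitehead and McCool to right-angled Artin groups. For compact special groups, finite generation of the outer automorphism group is due to Fioravanti \cite{Fi2}.

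\noindent
{\bf 2.} Several of our ideas have classical sources. The exchange argument for minimal cuts is modelled on least area surfaces \cite{FHS} and on minimal cuts in graphs \cite{GH,DD}. Our types are a version of the factor systems of \cite{BHS}. The group $G$ imitates the way in which Wise closes up quasiflats in relatively hyperbolic groups \cite{Wi}. That affine subgroups are what prevents the cubulation of $W$ from being cocompact was shown by Caprace \cite{Ca}.

\noindent
{\bf 3.} In Theorem \ref{thm1}, tuples cannot be replaced by the subgroups which they generate. Indeed, the Coxeter group $(\mathbb Z_2*\mathbb Z_2*\mathbb Z_2)^2$ contains $F\times F$ with finite index, where $F$ is free of arbitrarily large rank. A subgroup of $F\times F$ lies in the orbit of $F\times F$ only if it equals $F\times F$, and this equality is undecidable \cite{Mi}.

\noindent
{\bf 4.} The algorithm of Theorem \ref{thm1} depends on $W$ through $\Sigma$ and $\kappa$. We do not show how to compute these from the Coxeter matrix.

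\smallskip
\noindent
Section \ref{sec2} collects the known facts which we need. The group $G$ is constructed in Section \ref{sec3}. Cuts are introduced in Section \ref{sec4}, and those of least weight are studied in Section \ref{sec5}. In Section \ref{sec6} we prove Theorem \ref{main}, from which all the statements above are deduced in Section \ref{sec7}.

\section{Preliminaries}\label{sec2}

\subsection{Cube complexes}

CAT(0) cube complexes carry their $\ell^1$-metric. We use the following standard facts about convex subcomplexes $C,C'$ (see \cite{Sa,BHS,Wi}). If they are disjoint, then some hyperplane separates them, and it crosses every hyperplane which crosses both. The gate projection of $C'$ to $C$ is convex, and its hyperplanes are those crossing both $C$ and $C'$. The convex subcomplexes having the same hyperplanes as $C$ fill a convex product $C\times C^\perp$, the \emph{parallel set} of $C$; the hyperplanes of $C^\perp$ are those which cross all hyperplanes of $C$. Finitely many pairwise intersecting convex subcomplexes have a common vertex.

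Two partitions of a set into two parts are \emph{nested} if some part of one is disjoint from some part of the other. A family of such partitions, only finitely many of which separate any two points, has a dual CAT(0) cube complex \cite{Sa}. Its hyperplanes are the partitions, and two of them cross precisely when they are not nested. A maximal cube is determined by its hyperplanes.

A free action of a group on a CAT(0) cube complex is \emph{special} if the quotient has a local isometry to the Salvetti complex of a finitely generated right-angled Artin group. The oriented edges then carry invariant labels. Crossing hyperplanes have distinct commuting labels. Two paths issuing from a vertex span a rectangle if each label of one is distinct from, and commutes with, each label of the other. The group is torsion-free, and each non-trivial element has a combinatorial axis \cite{Ha}.

\subsection{Walls of a Coxeter system}

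We identify reflections with their walls. Two distinct walls \emph{cross} if they generate a finite group. A \emph{chain} is a sequence of walls bounding nested half-spaces. Let $Y$ be the cube complex dual to the walls. By Niblo and Reeves \cite{NR}, it is locally finite and finite-dimensional, and $W$ acts properly on it. The chambers, that is, the elements of $W$, are vertices of $Y$. By Haglund and Wise \cite{HW}, some subgroup $W_0$ of finite index in $W$ acts specially on $Y$.

Let $b$ be the bilinear form of the geometric representation and let $(e_s)_{s\in S}$ be the simple roots. The non-zero coefficients of a positive root are at least $1$ \cite{Br}. The walls of two roots $\alpha,\beta$ cross if and only if $|b(\alpha,\beta)|<1$. If they are disjoint and each lies in the positive half-space of the other, then $b(\alpha,\beta)\le-1$ \cite{BH}.

Let $\PP$ be the set of irreducible affine parabolic subgroups of $W$ of rank at least $3$. The following is contained in \cite[Lemmas 2.1, 2.2 and 2.8]{CM}; part c) comes from the Grid Lemma of Caprace and Przytycki.

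\begin{lemma}\label{grid}
\begin{itemize}
\item[a)] The normalizer of $W_J\in\PP$ is $W_J\times W_{J^\perp}$, where $J^\perp$ is the set of elements of $S\setminus J$ commuting with $J$.
\item[b)] An irreducible affine reflection subgroup of rank at least $3$ is contained in a member of $\PP$.
\item[c)] There is a constant $m$ with the following property. Consider two chains of at least $m$ walls, such that each wall of the first crosses, and does not commute with, each wall of the second. Then the parabolic closure of the first chain belongs to $\PP$ and contains the second chain.
\end{itemize}
\end{lemma}

\subsection{Rips complexes}

Let $\Aut_T(W)$ be the stabilizer of $T$ in $\Aut(W)$. It has finite index, since $W$ has finitely many conjugacy classes of involutions. We put
$$d(\varphi,\psi):=\log\max_{s\in S}\max\{\ell(\varphi\psi^{-1}(s)),\ell(\psi\varphi^{-1}(s))\}.$$
This is a right-invariant pseudo-metric on $\Aut(W)$ with finite balls, and $\|\psi\g\|\le e^{d(\varphi,\psi)}\|\varphi\g\|$. A bound on the numbers $\ell(\psi\varphi^{-1}(s))$ alone confines $\psi\varphi^{-1}$ to a finite set, and therefore bounds $d(\varphi,\psi)$.

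For $\OO\subseteq\Aut(W)$, the simplices of $\Rips_\rho(\OO)$ are the subsets of $\OO$ of diameter at most $\rho$. By Brown's criterion \cite{Bn,Al}, a subgroup $M$ is of type $F_\infty$ if for each $\rho$ there is $\rho'$ such that every map from a sphere of dimension $\ge 0$ to $\Rips_\rho(M)$ is null-homotopic in $\Rips_{\rho'}(M)$.

\section{Affine parabolic subgroups}\label{sec3}

The goal of this section is the following proposition.

\begin{prop}\label{enlarge}
There is a group $G=K\rtimes W$ acting properly and cocompactly on a CAT(0) cube complex $X$, with set of hyperplanes $\HH$, such that the following holds.
\begin{itemize}
\item[(1)] A characteristic subgroup $G_0$ of finite index in $G$ acts specially on $X$.
\item[(2)] Each $\varphi\in\Aut_T(W)$ extends to an automorphism of $G$, and there is a permutation of $\HH$, also denoted by $\varphi$, which preserves crossing and non-crossing and satisfies $\varphi(gu)=\varphi(g)\varphi(u)$.
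\item[(3)] $K$ is the normal closure of a finite set $E$, and these extensions permute the conjugacy classes of the elements of $E$.
\end{itemize}
\end{prop}

\subsection{Depth}

Let $P=wW_Jw^{-1}\in\PP$. Its walls fall into $n\ge3$ parallel classes. Each class is a bi-infinite chain, and walls from different classes cross. The cube complex dual to these walls is thus $E_P\cong\mathbb R^n$. The Euclidean Coxeter complex of $P$ embeds in $E_P$ as a $P$-invariant affine subspace $A_P$, compatibly with the walls. The direction of $A_P$ is spanned by the translation vectors of $P$, which are integral.

For a vertex $y$ of $Y$, let $\dep_P(y)$ be the Euclidean distance from $A_P$ to the image of $y$ in $E_P$. Let $Y_P$ be the convex hull in $Y$ of the residue $wW_{J\cup J^\perp}$. It depends only on $P$, its hyperplanes are the walls of the normalizer of $P$, and it has $E_P$ as a direct factor.

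\begin{lemma}\label{deep}
There is a constant $c$ such that, if $\dep_P(y)>c$, then all cubes containing $y$ lie in $Y_P$.
\end{lemma}

\begin{proof}
We may assume that $P=W_J$. As $Y_P$ is convex, it suffices to bound $\dep_P(y)$ for $y\notin Y_P$. Such a vertex lies on the negative side of a positive root $\beta$ whose support is not contained in $J\cup J^\perp$.

Let $V_J$ be the span of the $e_s$ with $s\in J$, and let $\nu$ be a vector with positive coefficients in the radical of $b|_{V_J}$. Then $b(e_s,\nu)$ vanishes for $s\in J\cup J^\perp$ and is negative otherwise. Hence $b(\beta,\nu)\le-\epsilon$ for some $\epsilon>0$ independent of $\beta$. We identify $A_P$ with $\{f\in V_J^*\mid f(\nu)=1\}$ and consider the point $f:=b(\beta,\cdot)/b(\beta,\nu)$.

Let $\alpha$ be a root of $W_J$. If its wall crosses that of $\beta$, then $|f(\alpha)|<1/\epsilon$, and this holds for a bounded number of roots. Otherwise, choose the sign of $\alpha$ so that its positive side contains the wall of $\beta$, and hence $y$. Then $b(\alpha,\beta)\le-1$, so that $f(\alpha)>0$. Thus boundedly many walls of $P$ separate $y$ from $f$.
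\end{proof}

\noindent
We call $y$ \emph{$P$-deep} if $\dep_P(y)>c$. If $y\in Y_{P'}$, then two parallel walls of $P'$ are adjacent to $y$, and their parabolic closure is $P'$ because proper parabolic subgroups of $P'$ are finite. Hence each vertex lies in finitely many $Y_{P'}$. If moreover $y$ is $P$-deep, then these two walls, and therefore $P'$, lie in the normalizer of $P$. As $P'$ is irreducible and infinite, this gives the following.

\begin{lemma}\label{commute}
If $y\in Y_{P'}$ is $P$-deep and $P\ne P'$, then $P$ and $P'$ commute.
\end{lemma}

\begin{lemma}\label{core}
For each $r$, the vertices $y$ with $\dep_P(y)\le r$ for all $P\in\PP$ form finitely many $W$-orbits.
\end{lemma}

\begin{proof}
Otherwise there are such vertices $y_n$ with $d(y_n,W)=d(y_n,1)\to\infty$. Let $D_n$ be the set of walls separating $1$ from $y_n$, and let $D$ be the set of walls lying in almost all $D_n$. After passing to a subsequence, $D$ is infinite. By Ramsey's theorem and the finite dimension of $Y$, it contains an infinite chain $t_1,t_2,\dots$

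We first note that $D\cap P$ is finite for each $P=wW_Jw^{-1}\in\PP$. Indeed, some chamber $c_n\in wW_J$ is separated from $y_n$ by at most $r'$ walls of $P$, with $r'$ independent of $n$. Hence $|D_n|\le d(c_n,y_n)\le|D_n\setminus P|+\ell(w)+r'$.

For each $i$, choose a shortest gallery from $1$ to a chamber adjacent to $t_i$, and let $u$ be a wall crossed by it. Then $u$ does not commute with $t_i$, since otherwise we could shorten the gallery by reflecting its final part in $u$. Moreover, if $u$ does not cross $t_i$, then it separates $1$ from $t_i$ and so belongs to $D$.

Passing to a subchain, we may assume that these galleries converge to an infinite minimal gallery. If almost all of its walls were in $D$, then a chamber far out on it would be closer than $1$ to $y_n$ for large $n$. Hence it crosses an infinite chain $u_1,u_2,\dots$ of walls outside $D$. For all large $i$, each of $u_1,\dots,u_m$ crosses $t_i$ and does not commute with it. By Lemma \ref{grid} c), the parabolic closure of $u_1,\dots,u_m$ is a member of $\PP$ containing almost all $t_i$. This is a contradiction.
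\end{proof}

\subsection{Proof of Proposition \ref{enlarge}}

Label $Y$ by means of the special action of $W_0$. The labels along a parallel class of $P\in\PP$ are periodic, since $P\cap W_0$ contains a translation shifting that class. There are finitely many $W_0$-orbits in $\PP$, so we can fix an integer $N>2c$ divisible by all periods. Let $\Lambda_P$ be the group of translations of $E_P$ by vectors of $(N\mathbb Z)^n$ orthogonal to $A_P$. It is a lattice in the orthogonal complement of $A_P$, and it acts on $Y_P$ preserving labels.

Suppose that $P,P'\in\PP$ commute. Then they are simultaneously conjugate to standard parabolic subgroups, so $Y_P\cap Y_{P'}\neq\emptyset$. An element of $\Lambda_P$ moves vertices only across walls of $P$. Hence it preserves $Y_P\cap Y_{P'}$ and $\dep_{P'}$, and it commutes with $\Lambda_{P'}$ on this intersection.

Let $K$ be the free product of the $\Lambda_P$ modulo the relations $[\Lambda_P,\Lambda_{P'}]=1$ for commuting $P,P'$. Put $G:=K\rtimes W$. Let $X$ be the quotient of $K\times Y$ by the identifications
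$$(k,y)\sim(k\lambda^{-1},\lambda y)\qquad(\lambda\in\Lambda_P,\ y\in Y_P).$$
The group $G$ acts on $X$ by $kw\cdot(k',y):=(kwk'w^{-1},wy)$.

\smallskip\noindent
{\it Reduced vertices.} Call a vertex $y$ of $Y$ \emph{reduced} if it minimizes $\dep_P$ on $\Lambda_Py$ whenever it is $P$-deep. The groups $P$ for which a given vertex is $P$-deep commute pairwise, so we can minimize all these depths simultaneously by translations. By Lemma \ref{commute}, the vertex does not become deep for any further group. Hence each vertex of $X$ has a representative $(k,y)$ with $y$ reduced. Reduced vertices have uniformly bounded depths, so $G$ acts cocompactly by Lemma \ref{core}.

Let $y$ be reduced. We claim that the class of $(1,y)$ consists of the pairs
\begin{equation}\label{class}
\bigl((\lambda_1\cdots\lambda_j)^{-1},\ \lambda_1\cdots\lambda_jy\bigr),
\end{equation}
where $j\geq 0$, the $P_i$ are distinct and commute pairwise, $y\in Y_{P_i}$, and $1\ne\lambda_i\in\Lambda_{P_i}$. Indeed, $y':=\lambda_1\cdots\lambda_jy$ is $P_i$-deep for all $i$, because $y$ is reduced and $N>2c$. So if $y'\in Y_P$, then $P$ is one of the $P_i$ or commutes with all of them, and $y\in Y_P$. Thus the set of pairs \eqref{class} is closed under the identifications, as claimed.

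\smallskip\noindent
{\it Links and stabilizers.} By Lemma \ref{deep}, every cube at $y'$ is carried by $(\lambda_1\cdots\lambda_j)^{-1}$ to a cube at $y$, and these maps are compatible with the identifications. Hence the link of $(1,y)$ in $X$ is the link of $y$ in $Y$, and $X$ is non-positively curved.

By \eqref{class}, $K$ acts freely on vertices. If $kw$ fixes the class of $(1,y)$, then $wy=\lambda_1\cdots\lambda_jy$ as above. The depths of $wy$ are bounded, which leaves finitely many choices for the $\lambda_i$, hence for $w$. So $G$ acts properly.

\smallskip\noindent
{\it Simple connectivity.} The space $X$ is connected, because the $\Lambda_P$ generate $K$. A loop in $X$ is a concatenation of paths in copies $k_0Y,\dots,k_jY$ of $Y$, where $k_j=k_0$ and $k_i=k_{i-1}\lambda_i$ with $\lambda_i\in\Lambda_{P_i}$, the transitions taking place in $k_iY_{P_i}$. As $Y$ is simply connected and the $Y_P$ are connected, the free homotopy class of the loop depends only on $k_0$ and on the word $\lambda_1\cdots\lambda_j$. Applying a defining relation of $K$ to the word does not change this class, since the copies involved share a point in a translate of $Y_P$ or of $Y_P\cap Y_{P'}$. The word is trivial in $K$, so the loop is null-homotopic. Thus $X$ is CAT(0).

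\smallskip\noindent
{\it Conclusion.} The labels descend to $X$, and the description of the links shows that the torsion-free group $K\rtimes W_0$ acts specially. As $G$ is finitely generated, this gives (1).

Every square of $X$ lies in a copy of $Y$. Hence $\HH$ is the quotient of $K\times T$ by the relations $(k,t)\sim(k\lambda^{-1},\lambda t)$, where $t$ normalizes $P$ and $\lambda\in\Lambda_P$; here $\lambda$ shifts the parallel classes of $P$ and fixes the reflections centralizing $P$. Two hyperplanes cross exactly when they have representatives $(k,t)$ and $(k,t')$ such that $t$ crosses $t'$.

Let $\varphi\in\Aut_T(W)$. No member of $\PP$ properly contains another, so Lemma \ref{grid} b), applied to the images of these groups under $\varphi$ and $\varphi^{-1}$, shows that $\varphi$ permutes $\PP$. It preserves crossing. It also preserves consecutiveness in a parallel class, since two walls are consecutive precisely when they generate the same group as the whole class. Thus $\varphi$ induces an equivariant cubical isomorphism $E_P\to E_{\varphi(P)}$, which carries $\Lambda_P$ isometrically onto $\Lambda_{\varphi(P)}$. So $\varphi$ acts on $K$, on $G$ and on $\HH$, which gives (2). For (3), choose $r$ such that each $\Lambda_P$ is generated by its vectors of length at most $r$, and let $E$ be a set of representatives for the $W$-orbits of these vectors. \qed

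\section{Cuts}\label{sec4}

From now on, $G$, $G_0$, $X$, $\HH$ and $E$ are as in Proposition \ref{enlarge}.

\subsection{Types}

For $U\subseteq\HH$, let $U^\perp$ be the set of hyperplanes crossing every member of $U$, and let $H_U$ be the group of elements of $G_0$ stabilizing every member of $U$. A \emph{type} is a non-empty set $U$ with $U=U^{\perp\perp}$. Two types $U,U'$ are \emph{orthogonal} if $U'\subseteq U^\perp$. The next lemma is essentially known; compare \cite[Section 8]{BHS}.

\begin{lemma}\label{types}
\begin{itemize}
\item[a)] An element $\gamma\ne1$ of $G_0$ lies in $H_U$ if and only if all hyperplanes crossing an axis of $\gamma$ lie in $U^\perp$. In particular, $H_U=H_{U^{\perp\perp}}$ and $H_U\cap H_{U^\perp}=1$, and $H_U$ contains $\gamma$ if it contains a non-trivial power of $\gamma$.
\item[b)] There are finitely many $G$-orbits of types, and ascending sequences of types are stationary.
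\item[c)] To each type $U$ is canonically attached a convex subcomplex $\Pi_U$ whose set of hyperplanes is $U\cup U^\perp$. The groups $H_U$ and $H_{U^\perp}$ are finitely generated and commute, and $N_U:=H_U\times H_{U^\perp}$ acts cocompactly on $\Pi_U$. In particular, $N_U$ has finite index in $\Stab_G(U)$.
\item[d)] There are finitely many $G$-orbits of tuples of pairwise orthogonal types.
\end{itemize}
\end{lemma}

\begin{proof}
a) If $\gamma u=u$, the axis stays at bounded distance from $u$. If one of its hyperplanes did not cross $u$, then the translates of that hyperplane under $\langle\gamma\rangle$ would contradict this. Conversely, suppose that $u$ crosses all hyperplanes of the axis, and let $x$ be a vertex of the axis. The hyperplanes separating $x$ from $u$ separate the whole axis from $u$, so they too cross all its hyperplanes. Hence a shortest path from $x$ across $u$ spans a rectangle with the segment from $x$ to $\gamma x$. The opposite side has the same labels, so it is the $\gamma$-translate of that path. Thus $\gamma u=u$.

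b) For a set $\Delta$ of labels, a \emph{$\Delta$-fibre} is a component of the union of the cubes with labels in $\Delta$. Fibres are convex, they form finitely many $G_0$-orbits, and their stabilizers in $G_0$ act cocompactly on them.

Let $C$ be a $\Delta$-fibre and $u\in\HH$. Take a shortest path from $C$ across $u$, starting at $y\in C$, and let $\Delta'$ consist of the labels in $\Delta$ which are distinct from and commute with all labels of this path. The hyperplanes of the $\Delta'$-fibre $C'$ through $y$ cross $u$, by the rectangle property. Conversely, a hyperplane of $C$ which crosses $u$ crosses all hyperplanes of the path. Hence the gate projection to $C$ of the near side of the carrier of $u$ lies in $C'$. So the hyperplanes of $C'$ are exactly those of $C$ which cross $u$.

Start from $C=X$, and repeat this step as long as some $u\in U$ fails to cross a hyperplane of $C$. The set $\Delta$ decreases each time. We conclude that $U^\perp$ is the set of hyperplanes of a fibre, and that $U^\perp=U_0^\perp$ for a finite $U_0\subseteq U$. This holds for every $U\subseteq\HH$, and b) follows.

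c) Let $\Pi_U=C\times C^\perp$ be the parallel set of a fibre $C$ with hyperplanes $U^\perp$. The group $H_U$ acts trivially on $C^\perp$. By a), it contains the stabilizer of $C$ in $G_0$, so it acts cocompactly on the factor $C$. Since $U$ is also the set of hyperplanes of a fibre, the same holds for $H_{U^\perp}$ with the factors exchanged. The assertions follow because $G_0$ acts freely.

d) Such a tuple has at most $\dim X$ members. If $U,U'$ are orthogonal, a hyperplane separating $\Pi_U$ from $\Pi_{U'}$ would lie in $U^\perp$, which is absurd. So the complexes $\Pi_U$ of a tuple have a common vertex. By b) and c), each vertex lies in $\Pi_U$ for only finitely many $U$.
\end{proof}

\subsection{Definition of cuts}

Let $\Omega$ be a non-empty free $G$-set with finitely many orbits, and put $V:=\Omega\sqcup\HH$. An \emph{arc} is an element of $\Omega\times V$. The group $G$ acts freely on arcs.

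\begin{definition}
A \emph{cut of type $U$} is a subset $A$ of $V\setminus U^\perp$, with \emph{complement} $A^*:=V\setminus(U^\perp\cup A)$, satisfying the following conditions.
\begin{itemize}
\item[(C1)] $A$ is $H_U$-invariant.
\item[(C2)] No hyperplane in $A$ crosses a hyperplane in $A^*$.
\item[(C3)] For each $G$-orbit $\varepsilon$ of arcs, the arcs in $\varepsilon$ which are \emph{cut} by $A$, that is, have one end in $A$ and the other in $A^*$, form a finite number $n_\varepsilon(A)$ of $H_U$-orbits.
\end{itemize}
The type is part of the data.
\end{definition}

\noindent
By (C1), we have:
\begin{equation}\label{count}
\text{an arc in $\varepsilon$ is cut by at most $n_\varepsilon(A)$ translates of $A$ under $G$.}
\end{equation}

Here is the basic example. Choose an equivariant map from $\Omega$ to the vertices of $X$, and a half-space bounded by $u\in\HH$. The points of $\Omega$ mapped into it, together with the hyperplanes other than $u$ contained in it, form a cut of type $\{u\}^{\perp\perp}$. Condition (C3) holds because $H_{\{u\}}$ acts cocompactly on $u$.

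Let $A$ be a cut of type $U$ and let $\gamma\in G_0\setminus H_U$. By Lemma \ref{types} a), the translates of an arc under $\langle\gamma\rangle$ lie in distinct $H_U$-orbits, so only finitely many of them are cut. Hence, for $x\in\Omega$, the point $\gamma^nx$ stays in $A$ or stays in $A^*$ as $n\to+\infty$, and the side does not depend on $x$. We say that this side contains the \emph{end} $\gamma^+$, and we define $\gamma^-$ likewise. We say that $A$ \emph{cuts} $\gamma$ if $\gamma\notin H_U$ and $A$ contains exactly one end of $\gamma$.

\subsection{Corners}

Let $A,B$ be cuts of non-orthogonal types $U,U'$. We call the pair $(A,B)$ \emph{clean} if $A\cap U'^\perp=\emptyset=B\cap U^\perp$. This can always be achieved by passing to complements. Indeed, there exists $u'\in U'\setminus U^\perp$, and by (C2) all of $U'^\perp\setminus U^\perp$ lies on the same side of $A$ as $u'$; the same argument applies to $B$.

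\begin{lemma}\label{corner}
Let $(A,B)$ be clean, and put $U'':=(U\cup U')^{\perp\perp}$ and $J:=H_U\cap H_{U'}=H_{U''}$.
\begin{itemize}
\item[a)] For each $v\in V$, the set $\{h\in H_U\mid hv\in B\}$ is a finite union of cosets $Jh$.
\item[b)] $A\cap B$ is a cut of type $U''$.
\end{itemize}
\end{lemma}

\begin{proof}
a) If $U^\perp\subseteq U'^\perp$, then $J=H_U$. Otherwise, choose $u\in U\setminus U'^\perp$. It crosses a member of $U^\perp\setminus U'^\perp\subseteq B^*$, so $u\in B^*$. Fix $x\in\Omega$. If $hv\in B$, then $B$ cuts one of the arcs $h(x,u)=(hx,u)$ and $h(x,v)$. By (C3), this confines $h$ to finitely many right cosets of $H_{U'}$, hence of $J$.

b) Put $Q:=A\cap B$. We have $U''^\perp=U^\perp\cap U'^\perp$, and cleanness implies that $Q^*=A^*\cup B^*$. This gives (C2), and (C1) is clear. An arc cut by $Q$ is cut by $A$ and has an end in $B$, or vice versa. So (C3) follows from a) and from the symmetric statement.
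\end{proof}

\subsection{Essential pairs}

\begin{definition}
A pair $(\gamma,U)$ is \emph{essential} if $\gamma$ is cut by some cut of type $U$, but by no cut whose type properly contains $U$.
\end{definition}

\noindent
Cuts can be pulled back along equivariant maps $\Omega'\to\Omega$, so this notion does not depend on $\Omega$. Every $\gamma\in G_0\setminus\{1\}$ belongs to an essential pair, by Lemma \ref{types} b) and the basic example applied to a hyperplane crossing an axis of $\gamma$.

Let $\partial U$ be the set of hyperplanes which do not cross $\Pi_U$ but whose carrier meets it. It consists of finitely many $N_U$-orbits.

\begin{lemma}\label{terminal}
If $(\gamma,U)$ is essential, then one of the following holds.
\begin{itemize}
\item[(E1)] There is $1\neq z\in H_{U^\perp}$ such that a cut of type $U$ contains $\gamma^\pm$ if and only if it contains $z^\pm$.
\item[(E2)] There are $u^+,u^-\in\partial U$ such that a cut of type $U$ contains $\gamma^\pm$ if and only if it contains $u^\pm$.
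\end{itemize}
\end{lemma}

\begin{proof}
If a positive power of $\gamma$ lies in $N_U$, then its component in $H_{U^\perp}$ satisfies (E1). Otherwise, both rays of an axis of $\gamma$ leave every neighbourhood of $\Pi_U$, by Lemma \ref{types} c). So some hyperplane $u$ separates $\Pi_U$ from a tail of the positive ray. Choosing it as close as possible to $\Pi_U$, we have $u\in\partial U$.

Map some point of $\Omega$ to the axis, and let $B$ be the cut given by the half-space of $u$ containing that tail. Then $B\cap U^\perp=\emptyset$, and the type of $B$ is not orthogonal to $U$. Let $A$ be any cut of type $U$ with $u\in A^*$. By (C2), the pair $(A,B)$ is clean. The type of $A\cap B$ contains $U\cup\{u\}$, so $A\cap B$ does not cut $\gamma$.

We first take for $A$ a cut which cuts $\gamma$, and see that the negative ray does not end in the half-space $B$. For arbitrary $A$ as above, it follows that $A\cap B$ contains neither end of $\gamma$, whence $\gamma^+\in A^*$. Since we may exchange a cut with its complement, $u^+:=u$ is as required. We find $u^-$ in the same way.
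\end{proof}

\section{Minimal cuts}\label{sec5}

\subsection{Weights}

A \emph{weight} is a non-negative function $\omega$ on the countable set of $G$-orbits of arcs. We put $\omega(A):=\sum_\varepsilon\omega(\varepsilon)n_\varepsilon(A)$.

Let $F$ be a finite set of orbits such that the arcs of $F$ inside $\Omega$ connect $\Omega$, and such that each hyperplane is an end of an arc of $F$. Put $|A|:=\sum_{\varepsilon\in F}n_\varepsilon(A)$. Joining the ends of the arcs in an orbit $\varepsilon$ equivariantly by $F$-paths through $\Omega$, we find a constant $c_\varepsilon$ with $n_\varepsilon(A)\le c_\varepsilon|A|$ for all $A$. Hence (C3) need only be checked on $F$. Moreover, there is an everywhere positive weight $\eta$ with $\eta(A)\le|A|/2$ for all cuts $A$.

\begin{definition}
A weight is \emph{admissible} if it has the form $\omega=\upsilon+\delta(1_F+\eta)$, where $F$ and $\eta$ are as above, $\delta>0$, and $\upsilon$ is a weight supported in $F$. A cut $A$ is \emph{minimal for} an essential pair $(\gamma,U)$ if it minimizes $\omega$ among the cuts of type $U$ which cut $\gamma$. It is \emph{minimal} if it is minimal for some essential pair.
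\end{definition}

\noindent
Throughout this section, $\omega$ is admissible. Complements and $G$-translates of minimal cuts are minimal.

\begin{lemma}\label{exist}
Every essential pair has a minimal cut. For each $m$, the minimal cuts $A$ with $|A|\le m$ lie in a finite union of $G$-orbits which depends only on $F$ and $m$.
\end{lemma}

\begin{proof}
Let $(\gamma,U)$ be essential. Take the graph on $V\setminus U^\perp$ formed by the arcs of $F$, identify crossing hyperplanes, and divide by $H_U$. The resulting graph is connected, and the cuts of type $U$ are its vertex sets with finite edge boundary. Call a cut a \emph{bond} if its boundary is non-empty and minimal under inclusion among the non-empty boundaries.

If $A$ cuts $\gamma$ and is not a bond, then it is the symmetric difference of two cuts $A_1,A_2$ whose boundaries form a proper partition of that of $A$. One of them, say $A_1$, cuts $\gamma$. We have $\upsilon(A_1)\le\upsilon(A)$, $|A_1|=|A|-|A_2|$ and $\eta(A_1)\le\eta(A)+|A_2|/2$, so $\omega(A_1)<\omega(A)$. Iterating, we see that only bonds need to be considered.

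Only finitely many bonds of a given size contain a given edge $e$ \cite{TW}. Indeed, such a bond, if it has a second edge, contains a second edge of a fixed circuit through $e$, and one concludes by induction after deleting $e$.

Fix $x\in\Omega$. There is a connected $N_U$-invariant graph in $V\setminus U^\perp$ which contains $x$ and $\partial U$ and consists of finitely many $N_U$-orbits of arcs of $F$. By Lemma \ref{terminal}, a cut of type $U$ which cuts $\gamma$ cuts an arc of this graph. So the bonds of size at most $m$ which occur for some $\gamma$ form finitely many $N_U$-orbits. Both assertions follow, since $\omega(A)\ge\delta|A|$ and there are finitely many orbits of types.
\end{proof}

\subsection{Nestedness}

The following proposition is the key step.

\begin{prop}\label{nested}
Two minimal cuts of non-orthogonal types induce nested partitions of $\Omega$.
\end{prop}

\begin{proof}
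Let $A$ and $B$ be minimal for $(\gamma,U)$ and $(\gamma',U')$ respectively. We may assume that $(A,B)$ is clean. Put $Q:=A\cap B$ and $H:=H_U$, and let $U''$ and $J$ be as in Lemma \ref{corner}. By that lemma, the number
$$q(v):=\#\{hJ\in H/J\mid v\in hQ\}$$
is finite for each $v$. For $j\ge1$, put $Q_j:=\{v\mid q(v)\ge j\}\subseteq A$. The function $q$ takes the same value on crossing hyperplanes outside $U^\perp$, and it changes only along arcs cut by some $hQ$. Hence $Q_j$ and $A\setminus Q_j$ are cuts of type $U$.

\smallskip\noindent
{\it Step 1. We may assume that $H_UQ$ contains no end of $\gamma$ and that $H_{U'}Q$ contains no end of $\gamma'$.}

Only finitely many of the arcs $\gamma^n(x,\gamma x)$ are cut by some $hQ$ with $h\in H$. So if $HQ$ contains an end of $\gamma$, then a single $hQ$ does, and this $hQ\subseteq A$ cuts $\gamma$. As $(\gamma,U)$ is essential, this forces $U''=U$. The symmetric statement holds for $\gamma'$. This settles the case where neither of $U,U'$ contains the other.

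If $U'\subsetneq U$, the condition on $\gamma'$ holds automatically, and $(A,B^*)$ is clean as well. Exchanging $B$ and $B^*$ if necessary, we arrange that $Q=HQ$ contains no end of $\gamma$. The case $U\subsetneq U'$ is symmetric.

If $U=U'$, all four choices of complements are clean, and we need one of the four intersections to contain none of the ends $\gamma^\pm,\gamma'^\pm$. Suppose that each contains one. Since $\gamma'^+$ and $\gamma'^-$ lie on different sides of $B$, so do $\gamma^+$ and $\gamma^-$. Thus $B$ cuts $\gamma$, and likewise $A$ cuts $\gamma'$. Then $\omega(A)=\omega(B)$, so $B$ is minimal for $(\gamma,U)$. We replace $\gamma'$ by $\gamma$, which leaves two intersections without ends.

\smallskip\noindent
{\it Step 2. The exchange.}

For disjoint $H$-invariant subsets $V_1,V_2$ of $V$, let $[V_1,V_2]_H$ be the total weight of the $H$-orbits of arcs with one end in each. We use the same notation for $J$. By Step 1, $A\setminus Q_j$ cuts $\gamma$. Hence $\omega(A)\le\omega(A\setminus Q_j)$, that is,
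$$[Q_j,A^*]_H\le[Q_j,A\setminus Q_j]_H.$$
We sum over $j$. On the left, an arc between $v\in A$ and $A^*$ is counted $q(v)$ times, so the sum is $[Q,A^*]_J$. On the right, an arc with ends $v,v'\in A$ is counted $|q(v)-q(v')|$ times. This is at most the number of cosets $hJ$ for which $hQ$ cuts the arc, so the sum is at most $[Q,A\setminus Q]_J$. By cleanness, $A\setminus Q=A\cap B^*$. Omitting the index $J$, we obtain
$$[Q,A^*\cap B]+[Q,A^*\cap B^*]\le[Q,A\cap B^*].$$
By symmetry,
$$[Q,A\cap B^*]+[Q,A^*\cap B^*]\le[Q,A^*\cap B].$$
All terms are at most $\omega(Q)<\infty$, so $[Q,A^*\cap B^*]=0$. Since every arc has positive weight, one of $Q$ and $A^*\cap B^*$ is disjoint from $\Omega$.
\end{proof}

\subsection{Filling families}

\begin{definition}
A $G$-invariant set of cuts is \emph{filling} if, for each essential pair $(\gamma,U)$, it contains a cut of type $U$ which cuts $\gamma$.
\end{definition}

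\begin{prop}\label{select}
There is a number $n_0$, independent of $\Omega$ and $\omega$, such that some filling family consists of at most $n_0$ orbits of minimal cuts.
\end{prop}

\begin{proof}
By Lemma \ref{types} b), it suffices to treat one type $U$. Put $M:=H_{U^\perp}$. Let $r$ be the minimal number of generators of $M$ and let $m$ be the number of $N_U$-orbits in $\partial U$. As long as possible, choose an essential pair $(\gamma_i,U)$ such that no $M$-translate of $A_1,\dots,A_{i-1}$ cuts $\gamma_i$, and a cut $A_i$ which is minimal for it. We show that if $k$ steps can be made, then $k\le2r+m$.

By Proposition \ref{nested} and \eqref{count}, the partitions of $\Omega$ given by the $M$-translates of $A_1,\dots,A_i$ are dual to a tree $\mathcal T_i$. It has $i$ orbits of edges, and collapsing the last orbit yields $\mathcal T_{i-1}$. The group $M$ acts freely on the set of $H_U$-orbits of arcs. By (C3), edge stabilizers are therefore finite, hence trivial.

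For each $j\le k$ such that $\gamma_j$ satisfies (E2), the sides containing $\gamma_j^+$ define a vertex of $\mathcal T_i$. Indeed, they intersect pairwise in $\Omega$, and only finitely many of our cuts separate a given point of $\Omega$ from $u_j^+$. The same holds for $\gamma_j^-$. We \emph{mark} these vertices and their translates; they form at most $m$ orbits. Now consider $\gamma_i$. In case (E1), the element $z$ is hyperbolic in $\mathcal T_i$ and elliptic in $\mathcal T_{i-1}$. In case (E2), two distinct marked vertices of $\mathcal T_i$ have the same image in $\mathcal T_{i-1}$.

Call a vertex \emph{occupied} if it is marked or has non-trivial stabilizer. Let $b_i$ be the first Betti number of $M\backslash\mathcal T_i$, and let $s_i$ be the number of its occupied vertices. By Grushko's theorem, $2b_i+s_i\le2r+m$. It remains to see that $2b_i+s_i$ is strictly increasing.

Consider the edge of $M\backslash\mathcal T_i$ given by $A_i$. If it is a loop, then $b_i=b_{i-1}+1$ and $s_i\ge s_{i-1}-1$. If it joins two distinct occupied vertices, then $b_i=b_{i-1}$ and $s_i=s_{i-1}+1$. In the remaining case, each collapsed subtree is a star whose leaves are unoccupied and whose stabilizer fixes its centre. Such a collapse neither makes a hyperbolic element elliptic nor identifies marked vertices. So this case does not occur.
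\end{proof}

\begin{lemma}\label{continuous}
Let $\omega_b=\upsilon_b+\delta(1_F+\eta)$ be admissible weights, where $\upsilon_b$ depends continuously on a point $b$ of a compact space. Then each $b$ has a neighbourhood $O_b$ such that, for $b'\in O_b$, every $\omega_{b'}$-minimal cut is $\omega_b$-minimal.
\end{lemma}

\begin{proof}
Comparison with one filling family having finitely many orbits bounds $|A|$ for all $b$ and all $\omega_b$-minimal $A$. By Lemma \ref{exist}, these cuts lie in finitely many orbits. The finitely many strict inequalities between their $\omega_b$-weights persist near $b$.
\end{proof}

\section{From cuts to automorphisms}\label{sec6}

Throughout this section, \emph{bounded} means bounded independently of $\Omega$, of the weights and of the peripheral structure. Let $\pi\colon G\to W$ be the projection, and let $x_0\in\Omega$ be a base point.

\subsection{The dual cube complex}

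Let $\FF$ be a filling family consisting of at most $2n_0$ orbits of cuts, all minimal for the same admissible weight. Let $Z$ be the cube complex dual to the induced partitions of $\Omega$. Points of $\Omega$ define vertices of $Z$, and their distance $d_\FF(x,y)$ is the number of these partitions which separate them.

\begin{lemma}\label{covolume}
The group $G_0$ acts freely on $Z$, with a bounded number of orbits of cubes of bounded dimension.
\end{lemma}

\begin{proof}
Let $1\ne\gamma\in G_0$ and let $A\in\FF$ cut $\gamma$. The partitions given by the $\gamma^jA$ are distinct, and each of them separates $\gamma^{-n}x_0$ from $\gamma^nx_0$ for large $n$. So $\gamma$ has unbounded orbits in $Z$.

By Proposition \ref{nested}, the hyperplanes of a cube come from cuts of pairwise orthogonal types $U_1,\dots,U_k$. In particular, $\dim Z\le\dim X$. By Lemma \ref{types} d), it suffices to count maximal cubes for a fixed tuple of types. The cuts of type $U_i$ in $\FF$ form at most $2n_0[\Stab_G(U_i):N_{U_i}]$ orbits under $H_{U_i^\perp}$. For $j\ne i$, this group lies in $H_{U_j}$, so it fixes every cut of type $U_j$. Hence the tuples of cuts in $\FF$ of types $U_1,\dots,U_k$ form a bounded number of $G_0$-orbits. A maximal cube is determined by such a tuple.
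\end{proof}

\noindent
In particular, there is a bounded integer $r_0$ such that every point of $Z$ is within distance $r_0$ of $Gx_0$.

\begin{lemma}\label{adapted}
For each $D$ there is $C$ with the following property. If each $a\in E$ satisfies $d_\FF(x,ax)\le D$ for some $x\in\Omega$, then there is $\psi\in\Aut(W)$ such that:
\begin{itemize}
\item[(A1)] $\ell(\psi\pi(g))\le C(d_\FF(x_0,gx_0)+1)$ for all $g\in G$;
\item[(A2)] each $s\in S$ equals $\psi\pi(g)$ for some $g\in G$ with $d_\FF(x_0,gx_0)\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{covolume}, the set $\Gamma:=\{g\in G\mid d_\FF(x_0,gx_0)\le2r_0+1\}$ has bounded size. Each $g$ is a product of at most $d_\FF(x_0,gx_0)+1$ of its elements. As $Z$ is simply connected, the relations of length at most $3$ in $\Gamma$ define $G$ \cite[Theorem I.8.10]{BrH}. Each $a\in E$ has a conjugate moving $x_0$ by at most $D+2r_0$. Adding these conjugates as relators, we get a presentation of $W=G/K$ of bounded size.

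Only finitely many presentations arise in this way. For each of them, fix once and for all an isomorphism from the presented group onto $W$. Composing it with the inverse of the isomorphism induced by $\pi$ gives $\psi$.
\end{proof}

\noindent
We call such a $\psi$ \emph{adapted} to $\FF$. If $\FF\subseteq\FF'$, then $d_\FF\le d_{\FF'}$. So if $\psi$ and $\psi'$ are adapted to $\FF$ and $\FF'$ respectively, then
\begin{equation}\label{close}
\ell(\psi\psi'^{-1}(s))\le C(C+1)\quad\text{for all }s\in S.
\end{equation}

\subsection{Sublevel sets of the length}

For a peripheral structure $\g$, put
$$\OO_L:=\{\varphi\in\Aut(W)\mid\|\varphi\g\|\le L\}.$$

\begin{theorem}\label{main}
There is $\kappa_0\ge1$, and for each $\rho\ge0$ there is $\rho'\ge\rho$, such that the following holds for all $\g$ and all $L\ge1$. Every map from a sphere to $\Rips_\rho(\OO_L\cap\Aut_T(W))$ is null-homotopic in $\Rips_{\rho'}(\OO_{\kappa_0L})$.
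\end{theorem}

\begin{proof}
We may assume that the map $f$ is simplicial, defined on a triangulated sphere $\mathbb S$. Let $\Phi$ be the finite set of vertices of its image. Choose representatives $g_i$ for the classes in $\g$, and let $\Omega$ be the free $G$-set with basis $x_0,\dots,x_k$ and $x_a$, $a\in E$. Write $\langle x,g\rangle$ for the weight which is $1$ on the orbit of the arc $(x,gx)$ and $0$ elsewhere. Put
$$\mu:=\frac1L\sum_{i=0}^k\sum_{g\in g_i}\langle x_i,g\rangle+\sum_{a\in E}\langle x_a,a\rangle,\qquad \sigma_\varphi:=\sum_{s\in S}\langle x_0,\varphi^{-1}(s)\rangle.$$

\smallskip\noindent
{\it Step 1. Comparison cuts.}

By Proposition \ref{select}, we can fix once and for all a filling family $\FF_0$ with finitely many orbits for the free $G$-set $G$. For $A\in\FF_0$, the number $\langle1,g\rangle(A)$ is at most a constant times the word length of $g$ in $G$.

Let $\varphi\in\Phi$. Put $c_0:=1$, choose $c_1,\dots,c_k\in W$ such that the tuples $c_i^{-1}\varphi(g_i)c_i$ have total length $\|\varphi\g\|\le L$, and choose $c_a\in G$ with $c_a^{-1}\varphi(a)c_a\in E$. Map $V$ to $G\sqcup\HH$ by $gx_j\mapsto\varphi(g)c_j$ for each basis element $x_j$, and by $u\mapsto\varphi(u)$ on $\HH$. By Proposition \ref{enlarge}, the preimages of the members of $\FF_0$ form a filling family $\FF_\varphi$ with finitely many orbits. The orbit of $(x_j,gx_j)$ is mapped bijectively onto that of $(1,c_j^{-1}\varphi(g)c_j)$. Hence there is a bounded $C_1\geq 1$ such that
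\begin{equation}\label{compare}
\mu(A)\le C_1\quad\text{and}\quad\sigma_{\varphi'}(A)\le C_1e^{d(\varphi,\varphi')}\qquad(A\in\FF_\varphi,\ \varphi'\in\Phi).
\end{equation}

\smallskip\noindent
{\it Step 2. A ball of weights.}

Choose $\rho_*$ larger than $\rho$ and than the diameter of $\Phi$. Let $\mathbb B$ be the ball obtained from $\mathbb S\times[e^\rho,e^{\rho_*}]$ by coning off $\mathbb S\times\{e^{\rho_*}\}$. To each $b\in\mathbb B$ we attach a probability vector $p$ on $\Phi$ and a number $\tau\geq 1$. On the cylinder, $p$ is given by the barycentric coordinates of $f$, and $\tau$ is the second coordinate. On the cone, $\tau=e^{\rho_*}$, and $p$ is extended linearly within the full simplex on $\Phi$. In both cases, the support of $p$ has diameter at most $\log\tau$. Put
$$\upsilon_b:=\tau\mu+\sum_{\varphi\in\Phi}p_\varphi\sigma_\varphi,\qquad\omega_b:=\upsilon_b+\delta(1_F+\eta).$$
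Here $F$ and $\eta$ are chosen so that all $\omega_b$ are admissible, and $\delta$ is so small that $\delta(1_F+\eta)$ is at most $C_1$ on all the families $\FF_\varphi$.

If $p_\varphi>0$, then $\omega_b\le3\tau C_1$ on $\FF_\varphi$, by \eqref{compare}. Since $\FF_\varphi$ is filling, every $\omega_b$-minimal cut $A$ satisfies
\begin{equation}\label{bound}
\tau\mu(A)+\sum_{\varphi\in\Phi} p_\varphi\sigma_\varphi(A)\le3\tau C_1.
\end{equation}

\smallskip\noindent
{\it Step 3. A ball of automorphisms.}

Let $\FF$ be a filling family of $\omega_b$-minimal cuts with at most $2n_0$ orbits. By \eqref{count} and \eqref{bound},
$$\frac1L\sum_i\sum_{g\in g_i}d_\FF(x_i,gx_i)+\sum_{a\in E}d_\FF(x_a,ax_a)\le6n_0C_1=:D.$$
So Lemma \ref{adapted} provides an adapted automorphism $\psi$, with a bounded constant $C$. Choose $h_i\in G$ with $d_\FF(x_i,h_ix_0)\le r_0$ and $h_0=1$, and apply (A1) to the entries of the tuples $h_i^{-1}g_ih_i$. At most $L$ entries are non-trivial, so
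$$\|\psi\g\|\le C(D+2r_0+1)L=:\kappa_0L.$$

For each $b$, choose a family $\FF_b$ as in Proposition \ref{select} and an automorphism $\psi_b\in\OO_{\kappa_0L}$ adapted to it. Let $O_b$ be as in Lemma \ref{continuous}. For $b'\in O_b$, the family $\FF_b\cup\FF_{b'}$ consists of $\omega_b$-minimal cuts, so it too has an adapted automorphism. Applying \eqref{close} twice, we get $d(\psi_b,\psi_{b'})\le r_1$ for a bounded $r_1$.

Triangulate $\mathbb B$ so finely that each simplex lies in some $O_b$ and that the triangulation of $\partial\mathbb B=\mathbb S$ refines the given one. Then $b\mapsto\psi_b$ defines a simplicial map $\mathbb B\to\Rips_{2r_1}(\OO_{\kappa_0L})$.

\smallskip\noindent
{\it Step 4. The boundary.}

Let $b\in\partial\mathbb B$, so that $\tau=e^\rho$. Let $m_\rho$ be the size of a ball of radius $\rho$ in $\Aut(W)$. Then $p_\varphi\ge1/m_\rho$ for some $\varphi$, and \eqref{bound} gives $\sigma_\varphi\le3m_\rho e^\rho C_1$ on $\FF_b$. By \eqref{count} and (A1), the lengths $\ell(\psi_b\varphi^{-1}(s))$ are bounded in terms of $\rho$. Hence so is the distance from $\psi_b$ to each vertex of a simplex of the $\rho$-Rips complex containing $f(b)$. For some $\rho'\ge2r_1$ depending only on $\rho$, the straight-line homotopy between $f$ and the restriction of our map to $\partial\mathbb B$ therefore takes place in $\Rips_{\rho'}(\OO_{\kappa_0L})$.
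\end{proof}

\section{Proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}}\label{sec7}

\subsection*{Proof of Theorem \ref{thm3}}

Write $\varphi=\theta\varphi'$, where $\varphi'\in\Aut_T(W)$ and $\theta$ belongs to a fixed finite set of coset representatives. Then $\|\varphi'\g\|$ is at most a constant times $\|\varphi\g\|$. Apply Theorem \ref{main} with $\rho=0$ and $L=\max\{1,\|\g\|,\|\varphi'\g\|\}$ to the $0$-sphere mapped to $1$ and $\varphi'$. We obtain a sequence from $1$ to $\varphi'$ in $\OO_{\kappa_0L}$ whose steps have size at most $\rho'$. If $\|\g\|=0$, all lengths vanish; otherwise the term $1$ in $L$ can be omitted. So we may take for $\Sigma$ the union of the ball of radius $\rho'$ about $1$ and the coset representatives. \qed

\subsection*{Proof of Theorem \ref{thm1}}

Suppose first that two tuples $g$ and $c^{-1}gc$ both have total length at most $n$. The sum of the displacement functions of the entries of $g$ is convex on the Davis complex, which is CAT(0). So it is $O(n)$ along the geodesic between the chambers $1$ and $c$. Following this geodesic by a gallery, we pass from $g$ to $c^{-1}gc$ by conjugating by one element of $S$ at a time, through tuples of total length $O(n)$.

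Now let two peripheral structures of the same shape be given by lists of words of total length at most $L$. Consider the finite graph whose vertices are the lists of tuples of that shape with total length at most $\kappa_1L$. An edge applies an element of $\Sigma$ to the whole list, or conjugates one tuple $g_i$ with $i\ge1$ by an element of $S$. By Theorem \ref{thm3} and the previous paragraph, there is a constant $\kappa_1$ depending only on $(W,S)$ such that the two structures lie in the same orbit if and only if the two lists lie in the same component. A path between them spells out an automorphism. The size of the graph is exponential in that of the input, and the word problem in $W$ is solvable in polynomial time \cite{BH}. \qed

\subsection*{Proof of Theorem \ref{thm2}}

Let $M$ be the stabilizer of $\g$, and put $M_T:=M\cap\Aut_T(W)$ and $L:=\|\g\|+1$. The orbit of $\g$ contains finitely many structures of length at most $\kappa_0L$. Hence $\OO_{\kappa_0L}$ is a finite union of cosets $\theta M_T$. As $d$ is right-invariant, there is a retraction $\OO_{\kappa_0L}\to M_T$ moving each point by at most some $r$. By Theorem \ref{main}, every map from a sphere to $\Rips_\rho(M_T)$ is null-homotopic in $\Rips_{\rho'+2r}(M_T)$. So $M_T$, and with it $M$, is of type $F_\infty$.

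If $g_0$ is empty, then $M$ contains $\Inn(W)$, which is of type $F_\infty$. Hence so is $M/\Inn(W)$ \cite[Section 7.2]{Ge}. \qed

\subsection*{Proof of Corollary \ref{cor}}

The maximal spherical subsets of a Coxeter generating set correspond bijectively to the conjugacy classes of maximal finite subgroups of $W$. This bounds its rank and its finite labels. So there are finitely many $\Aut(W)$-orbits of Coxeter generating sets. Assertion a) follows by applying Theorem \ref{thm1} to the tuples taken from a fixed set of representatives.

For b), let $\mathcal R$ be the graph whose vertices are the sharp-angled Coxeter generating sets and whose edges are the steps allowed in the statement. It is connected by \cite{Fi}. Being sharp-angled with respect to one another is an equivalence relation \cite[Appendix A]{CP}, and $W$ has finitely many conjugacy classes of pairs generating a finite group. Hence the stabilizer $\mathcal A$ of $\mathcal R$ has finite index in $\Aut(W)$ and has finitely many orbits of vertices. Choose $\varphi,\varphi'\in\mathcal A$ such that $\varphi(R)$ and $\varphi'(R')$ lie in a fixed finite set of representatives.

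Apply Theorem \ref{thm3} to $\varphi\g$ and $\varphi'\varphi^{-1}$, and move each term of the resulting sequence a bounded distance into $\mathcal A$. This gives $\varphi=\varphi_0,\dots,\varphi_m=\varphi'$ in $\mathcal A$, with steps of bounded size, such that $\|\varphi_i\g\|$ is at most a constant times $\max\{\|\g\|_R,\|\g\|_{R'}\}$. Fix a finite connected subgraph $\mathcal R_0$ containing the representatives and the sets $\theta(S)$ for all $\theta\in\mathcal A$ within one step of $1$. The subgraphs $\varphi_i^{-1}(\mathcal R_0)$ meet consecutively, so their union contains a path from $R$ to $R'$. For $R''\in\mathcal R_0$, the length $\|\g\|_{\varphi_i^{-1}(R'')}=\|\varphi_i\g\|_{R''}$ is at most a constant times $\|\varphi_i\g\|$. \qed

\end{document}
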